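# The genus zero GV/DT correspondence for all Fano threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cao conjectured a multiple cover formula relating the $K_Y$-twisted genus zero Gromov–Witten invariants of a Fano threefold $Y$ to its Donaldson–Thomas invariants of one-dimensional stable sheaves. We prove it for every smooth Fano threefold, every curve class and all primary insertions, with the predicted sign. We also prove his equivariant conjecture for local curves in all degrees. Both follow from an identity of homology classes on the Chow variety, valid in families.

## 1. Introduction

Let $Y$ be a smooth complex projective Fano threefold, $\beta$ a nonzero curve class, and $k=-K_Y\cdot\beta$. The moduli space $M_\beta$ of one-dimensional stable sheaves with $[F]=\beta$ and $\chi(F)=1$ has a virtual class of dimension one [Th]. With $\mathcal F$ the universal sheaf, put $\tau(\gamma)=\pi_{M*}(\pi_Y^*\gamma\cup \mathrm{ch}_2\mathcal F)$ and

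$$\mathrm{DT}_\beta(\gamma_1,\dots,\gamma_n)=(-1)^{k-1}\int_{[M_\beta]^{\rm vir}}\prod_i\tau(\gamma_i),$$

$$\mathrm{GW}_\beta(\gamma_1,\dots,\gamma_n)=\int_{[\overline M_{0,n}(Y,\beta)]^{\rm vir}}e(R^1\pi_*f^*K_Y)\prod_i \mathrm{ev}_i^*\gamma_i .$$

Cao [C1, Conjecture 1.2] conjectured that

$$\mathrm{GW}_\beta(\gamma_1,\dots,\gamma_n)=\sum_{m\beta'=\beta}m^{n-3}\,\mathrm{DT}_{\beta'}(\gamma_1,\dots,\gamma_n).\tag{1}$$

This is the Cao–Maulik–Toda conjecture [CMT] for the Calabi–Yau fourfold $\mathrm{Tot}(K_Y)$, with an explicit orientation. It says that the $\mathrm{DT}_\beta$ are the Gopakumar–Vafa type invariants of Klemm–Pandharipande [KP].

### Previous results

- Cao [C1] proved (1) for lines on Fano hypersurfaces, for fibre classes of $S\times\mathbb P^1$ with $S$ del Pezzo, and for classes in $H_2(S)$ when $S$ is toric. He obtained the equivariant version for local curves in degree one, and in degree two for $|l_1|,|l_2|\le 10$.
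- There are low-degree computations for $\mathbb P^3$ [CT], for $V_5$ and $V_{22}$ [CLW, CW], and for the quadric up to degree four [CL].
- Cao [C2] recently proved (1) in all degrees for the noncompact threefold $\mathrm{Tot}\,\mathcal O_{\mathbb P^2}(-1)$, by torus localization.
- Karpov–Thimm [KT] proved the GW/PT correspondence and Klemm–Pandharipande integrality for Calabi–Yau fourfolds. Their correspondence concerns stable pairs rather than $M_\beta$.

To my knowledge, (1) was not known in all curve classes for any projective Fano threefold.

### New results

**Theorem 1.** *Formula (1) holds for every smooth projective Fano threefold, every $\beta$ and all $\gamma_i\in H^*(Y,\mathbb Q)$. It also holds for $Y=\mathrm{Tot}_S(L_1)$ whenever $S$ is a smooth projective surface and $L_1^{-1}$ and $L_1\otimes K_S^{-1}$ are ample.*

**Theorem 2** ([C1, Conjecture 1.10]). *Let $Y=\mathrm{Tot}_{\mathbb P^1}(\mathcal O(l_1)\oplus\mathcal O(l_2))$ with $l_1+l_2\ge-1$. Define $\mathrm{GW}_d,\mathrm{DT}_d\in\mathbb Q(\lambda_1,\lambda_2)$ as above, without insertions, by virtual localization for the fibrewise action of $(\mathbb C^*)^2$. Then for all $d\ge1$,*
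$$\mathrm{GW}_d=\sum_{m\mid d}m^{-3}\,\mathrm{DT}_{d/m}.$$

Both follow from a stronger statement. Let $Y\to T_0$ be a smooth morphism of relative dimension three between smooth quasi-projective varieties, with $K_{Y/T_0}^{-1}$ relatively ample. Measure degrees and stability with this line bundle. Let $Z_k$ be the Chow variety of compact effective 1-cycles of degree $k$ in the fibres, and let $[m]:Z_{k/m}\to Z_k$ be multiplication by $m$.

For $\chi$ coprime to $k$, let $M_{k,\chi}$ be the relative moduli space of compactly supported one-dimensional stable sheaves of degree $k$ and Euler characteristic $\chi$. Let $R_k$ be the relative space of unmarked genus zero stable maps of degree $k$. Writing $\rho$ for the cycle maps, define classes in $H^{\rm BM}_{2+2\dim T_0}(Z_k,\mathbb Q)$ by

$$\mathsf D_{k,\chi}=(-1)^{k-1}\rho_*[M_{k,\chi}]^{\rm vir},\qquad \mathsf G_k=\rho_*\big(e(R^1\pi_*f^*K_{Y/T_0})\cap[R_k]^{\rm vir}\big).$$

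**Theorem 3.** *If $\gcd(k,\chi)=1$, then*
$$\mathsf G_k=\sum_{m\mid k}m^{-3}\,[m]_*\mathsf D_{k/m,\chi}.$$

By induction on $k$, the class $\mathsf D_{k,\chi}$ is therefore independent of $\chi$ coprime to $k$. We do not address compact Calabi–Yau fourfolds or the descendent conjecture of [CT].

### Method

The strategy of reducing to transverse curves comes from Ionel–Parker [IP] and Pardon [Pa], and was adapted to fourfolds in [KT]. We use Pardon's graph trick and his idea of deforming a neighbourhood of a curve by regluing.

The additional ingredient is a cosection. A class $\eta\in H^1(K_Y)$, defined near a curve, deforms $\mathrm{Tot}(K_Y)$ to an affine bundle. It also gives a cosection, in the sense of Kiem–Li [KL], of the *threefold* obstruction sheaf. This cosection vanishes exactly at the sheaves that lift to the affine bundle. So we need no $\mathrm{DT}_4$ classes, orientations or wall-crossing, and the sign $(-1)^{k-1}$ comes out of the localization.

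## 2. Analytic families

Homology means Borel–Moore homology with rational coefficients. A *family* is a holomorphic submersion $\mathcal Y\to T$ of relative dimension three between Hausdorff, second countable complex manifolds. It need not be proper or surjective. Write $\Theta$ and $K$ for its relative tangent and canonical bundles, and put $L=K^{-1}$. All curves, cycles and supports of sheaves are compact and lie in fibres $Y_t$.

We use Grauert's coherence and base change theorems [BS, Ch. III], and the following standard facts.

**(P) Local projectivity** (see [BS, Ch. IV]). Let $W\to S$ be proper, with a line bundle that is ample on one fibre. Near that fibre, a power of the line bundle embeds $W$ in $\mathbb P^N\times S$. Moreover $W$ and its coherent sheaves are defined by polynomials with holomorphic coefficients. So, locally on $S$, they are pulled back from algebraic families.

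**(B) Barlet space** [Ba]. The 1-cycles form a reduced complex space, over which the reduced universal support $\mathcal C$ is proper. In a suitable chart $\Delta\times U$, with $U\subset\mathbb C^2$, a cycle is a branched cover of the disc $\Delta$, of some degree $e$. A family of cycles over a reduced base $S$ is holomorphic exactly when it is locally given by holomorphic maps $S\times\Delta\to\mathrm{Sym}^eU$. The maps $[m]$ are holomorphic, injective and proper.

Let $\mathcal Z_k$ be the space of cycles of $L$-degree $k$ on all of whose components $L$ is positive. By (P) it is open in the Barlet space. In the setting of Theorem 3 it is homeomorphic to $Z_k$.

For a cycle $z$, let $I_z$ be the ideal of its reduced support $|z|$ in its fibre, and let $z^{(r)}$ be the subspace defined by $I_z^r$. Let $\mathcal C^{(r)}\subset \mathcal Z_k\times_T\mathcal Y$ be defined by $I_{\mathcal C}^r$.

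**Lemma 2.1.** *(a) If $z$ has multiplicity at most $e$ at every point, then $z^{(r)}\subset \mathcal C^{(r)}_z\subset z^{(re)}$.*

*(b) Let $E$ be a vector bundle on $\mathcal Y$. Given finitely many classes in $H^1(\mathcal Y,E)$, the set of $z$ for which they span $H^1(\mathcal C_z^{(r)},E)$ is open.*

*Proof.* (a) The ideal $J$ of the fibre $\mathcal C_z$ is contained in $I_z$. Let $g$ be a germ in $I_z$ at a point where $z$ has multiplicity $e'\le e$. Take a small chart in which $z$ has degree $e'$ over $\Delta$. Consider $\prod_i(g-g(y_i))$, where the $y_i$ are the points of a nearby cycle over the given point of $\Delta$. By (B) this function is holomorphic. It vanishes on $\mathcal C$ and restricts to $g^{e'}$ over $z$. In characteristic zero such powers generate $I_z^{e'}$, so $I_z^e\subset J$.

(b) The map $p:\mathcal C^{(r)}\to\mathcal Z_k$ is proper with one-dimensional fibres, so $R^1p_*$ is right exact on coherent sheaves. Thus the coherent sheaf $R^1p_*E$ has fibres $H^1(\mathcal C^{(r)}_z,E)$. Apply Nakayama's lemma. ∎

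Fix $\chi$ coprime to $k$. Let $\mathcal M_k$ be the moduli functor of $L$-stable sheaves with Euler characteristic $\chi$ and cycle in $\mathcal Z_k$. Let $\mathcal R_k$ be the stack of genus zero stable maps with cycle in $\mathcal Z_k$. Analytic foundations for stable pairs are given in [Ka]; we supply the ones needed here.

**Proposition 2.2.** *$\mathcal M_k$ is a Hausdorff complex space with a universal sheaf, and $\mathcal R_k$ is a separated analytic Deligne–Mumford stack. The cycle maps $\rho$ from their reductions to $\mathcal Z_k$ are holomorphic and proper.*

*Proof.* By (P), applied to the support, a flat family of our sheaves is locally pulled back from an algebraic Quot scheme. So purity and stability are open conditions. Consider the stable $F$ for which $F\otimes L^n$ is globally generated with vanishing $H^1$, together with a basis of $H^0$. These form an open subspace $Q_n$ of the relative Douady space [Do, Po] of compactly supported quotients of $(L^{-n})^{\oplus(kn+\chi)}$.

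For two families of stable sheaves over a base $S$, the complex $R\pi_*R\mathcal Hom(\mathcal F,\mathcal F')$ is perfect and commutes with base change. Hence homomorphisms are represented by a linear space over $S$. Its fibres have dimension at most one, and their nonzero elements are isomorphisms. Its projectivization is therefore a closed subspace of $S$. This says that $\mathrm{PGL}\times Q_n\to Q_n\times Q_n$ is a closed embedding. The quotients $Q_n/\mathrm{PGL}$ thus exist and glue to a Hausdorff space $\mathcal M_k$. The line bundles $\det R\pi_*\mathcal F$ and $\det R\pi_*(\mathcal F\otimes L)$ have coprime weights $\chi$ and $\chi+k$, so a twist of $\mathcal F$ descends.

Charts for $\mathcal R_k$ are given by Douady spaces of maps from versal families of prestable curves.

In a chart as in (B), a flat family of pure sheaves is a vector bundle on $S\times\Delta$ with two commuting endomorphisms. The cycle is their joint spectrum, which varies holomorphically. For genus zero stable maps, apply this to the flat family of pure sheaves $f_*\mathcal O$.

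Finally, apply (P) to $\mathcal C^{(k)}\to\mathcal Z_k$. A pure sheaf with cycle $z$ is killed by $I_z^k$, so it lives on $\mathcal C_z^{(k)}$. So does a stable map with cycle $z$. Pull back the algebraic relative moduli spaces of stable sheaves and stable maps, which are proper over the base. In each, take the closed locus where the cycle of the object equals the base point $z$. Locally over $\mathcal Z_k$, the first locus surjects continuously onto $\mathcal M_k$, and the second, with its reduced structure, is the reduction of $\mathcal R_k$. This proves properness and separatedness. ∎

We use the Behrend–Fantechi virtual class [BF] in the analytic form used by Pardon [Pa].

**(V) Virtual classes.** Let $\mathcal W$ be a separated analytic Deligne–Mumford stack over a complex manifold $T$, with a perfect obstruction theory $\mathbb E\to\mathbb L_{\mathcal W/T}$ of rank $v$. The intrinsic normal cone $\mathfrak C$ is closed in the vector bundle stack $\mathfrak E=h^1/h^0(\mathbb E^\vee)$. The class $[\mathcal W]^{\rm vir}\in H_{2(v+\dim T)}(\mathcal W)$ is the one whose pullback to $\mathfrak E$ is $[\mathfrak C]$. It commutes with open restriction and with Gysin pullback to submanifolds of $T$. It equals $e(\mathrm{Ob})\cap[\mathcal W]$ when $\mathcal W$ is smooth over $T$. In the algebraic case it is the class of the usual virtual cycle.

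Stable maps carry their usual obstruction theory. For sheaves we use the Atiyah class, as in [HT].

**Proposition 2.3.** *$\mathcal M_k\to T$ has a perfect obstruction theory of rank one, compatible with base change, with $\mathrm{Ob}=\mathcal Ext^2_\pi(\mathcal F,\mathcal F)$. Its obstruction classes are the usual obstructions to extending sheaves.*

*Proof.* Put $\mathbb H=R\pi_*R\mathcal Hom(\mathcal F,\mathcal F)$. By stability and Serre duality, $\mathrm{Hom}(F,F)=\mathbb C$ and $\mathrm{Ext}^3(F,F)=\mathrm{Hom}(F,F\otimes K)^*=0$. Riemann–Roch gives $\chi(F,F)=0$. So
$$\mathbb E=\big(\mathrm{Cone}(\mathcal O\to\mathbb H)[1]\big)^\vee$$
is perfect of amplitude $[-1,0]$ and rank one.

The analytic Atiyah class [BuF] relative to $\mathcal Y$ lies in $\mathrm{Ext}^1(\mathcal F,\mathcal F\otimes\pi^*\mathbb L)$, where $\mathbb L=\mathbb L_{\mathcal M_k/T}$. By the projection formula it gives $\mathbb E\to(\mathbb H[1])^\vee\to\mathbb L$, compatibly with base change.

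By Nakayama's lemma, it suffices to show at each point $x=[F]$ that
$$\mathrm{Ext}^i(\mathbb L,\mathbb C_x)\to\mathrm{Ext}^{i+1}(F,F)$$
is bijective for $i=0$ and injective for $i=1$. For $i=0$ this is the usual description of the tangent space. For $i=1$, an element of the source is a square-zero extension $\mathcal M_k\subset\mathcal M'$ over $T$. By [BuF, Proposition 4.4], the product of any such extension class with the Atiyah class is the obstruction to extending the sheaf. If it vanishes, the extended sheaf gives a retraction $\mathcal M'\to\mathcal M_k$ over $T$, so the extension is trivial. ∎

## 3. Affine bundles and the cosection

Let $\mathcal Y\to B$ be a family and $\eta\in H^1(\mathcal Y,K)$. Let $q:\mathcal X\to\mathcal Y$ be the $K$-torsor with class $\eta$. Each fibre $X_b$ is a fourfold, with an exact sequence
$$0\to q^*K\to T_{X_b}\to q^*\Theta\to0 .$$
In particular $c_1(X_b)=0$. A map $f$ to $Y_b$ lifts to $X_b$ if and only if $f^*\eta=0$. The lift is unique if $H^0(f^*K)=0$.

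Let $\mathcal R_k^\eta$ be the stack of genus zero stable maps to the fibres of $\mathcal X$ whose projected cycle lies in $\mathcal Z_k$. It is the closed substack of $\mathcal R_k$ cut out by the section $f^*\eta$ of the bundle $R^1\pi_*f^*K$. We give it the virtual class of stable maps to $\mathcal X/B$, of relative dimension one. For an algebraic family with $\eta=0$, the standard formula for a concave line bundle gives

$$[\mathcal R_k^0]^{\rm vir}=e(R^1\pi_*f^*K)\cap[\mathcal R_k]^{\rm vir}.\tag{2}$$

**Lemma 3.1.** *Let $C\subset Y_b$ be an irreducible curve with $L\cdot C>0$. At most one irreducible compact curve $\tilde C\subset X_b$ lies over $C$, and it maps birationally to $C$.*

*Proof.* The map of normalizations $\tilde C^\nu\to C^\nu$ is finite, and $\eta$ vanishes on $\tilde C^\nu$. Taking the trace shows that $\eta$ vanishes on $C^\nu$, so the torsor has a section there. Since $K$ has negative degree, sections over $C^\nu$ and over $\tilde C^\nu$ are unique. Hence $\tilde C$ is the image of that section. ∎

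Using the trace map of relative duality [RRV], define a cosection on $\mathcal M_k$:
$$\sigma:\mathcal Ext^2_\pi(\mathcal F,\mathcal F)\xrightarrow{\ \cup\,\eta\ }\mathcal Ext^3_\pi(\mathcal F,\mathcal F\otimes K)\xrightarrow{\ \rm tr\ }\mathcal O .$$
Let $\mathcal M_k^\eta$ be the closed analytic subset where $\sigma$ is not surjective.

**Lemma 3.2.** *Every $F\in\mathcal M_k^\eta$ is of the form $q_*\tilde F$, where $\tilde F$ is a pure simple sheaf on $X_b$ with connected compact support. If this support is a smooth rational curve $\tilde C$ with normal bundle $\mathcal O\oplus\mathcal O(-1)^{2}$, then $\tilde F$ is a line bundle on $\tilde C$.*

*Proof.* By Serre duality, $\sigma$ vanishes at $F$ exactly when $\eta\cdot\mathrm{id}_F=0$ in $\mathrm{Ext}^1(F,F\otimes K)$. The fibrewise affine functions on $X_b$ form an extension $0\to\mathcal O\to\mathcal E\to L\to0$ with class $\pm\eta$. So the vanishing means that $F\to\mathcal E\otimes F$ has a retraction.

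Locally, a retraction is an action of a fibre coordinate on $F$. It therefore defines a coherent sheaf $\tilde F$, with support finite over that of $F$, such that $q_*\tilde F=F$. The sheaf $\tilde F$ is pure and simple because $F$ is. Its support is thus connected.

For the second statement, let $I$ be the ideal of $\tilde C$, and take $j$ maximal with $I^j\tilde F\ne0$. There is a surjection
$$\mathrm{Sym}^j(I/I^2)\otimes \tilde F/I\tilde F\to I^j\tilde F .$$
The bundle $\mathrm{Sym}^j(I/I^2)$ is globally generated. Hence one of its sections gives a nonzero map $\tilde F\to I^j\tilde F\subset\tilde F$. By simplicity this is an automorphism, so $I\tilde F=0$. A simple vector bundle on $\mathbb P^1$ has rank one. ∎

The next proposition is cosection localization [KL] in our setting. We prove it because the spaces are analytic and the cosection is relative. The half-plane argument is familiar from dimensional reduction [Da, Appendix].

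**Proposition 3.3.** *There is a class $[\mathcal M_k]^{\rm loc}\in H_{2(1+\dim B)}(\mathcal M^\eta_k)$ that pushes forward to $[\mathcal M_k]^{\rm vir}$ and has the following property. On an open set where $\mathcal M_k$ is smooth over $B$, the bundle $\mathrm{Ob}$ has rank $r$, and $\sigma$ is a transverse section of $\mathrm{Ob}^\vee$, the class equals $(-1)^r[\mathcal M_k^\eta]$.*

*Proof. Step 1: $\sigma$ vanishes on $\mathfrak C$, set-theoretically.*

Locally, write $\mathcal M_k=s^{-1}(0)\subset U$, with $U$ smooth over $B$ and $s:U\to\mathbb C^a$, so that $\mathbb E^\vee=[T_{U/B}\xrightarrow{ds}\mathcal O^a]$. Extend $\sigma$ to $\tilde\sigma:U\to(\mathbb C^a)^*$. We claim that

$$\tilde\sigma(\xi s)\in(s)\quad\text{for every vector field }\xi\text{ on }U,\text{ vertical or not.}\tag{3}$$

It suffices to check this in every Artinian quotient $A$ of a local ring of $\mathcal M_k$. The field $\xi$ gives a map $\mathrm{Spec}\,A[\epsilon]\to U\to B$, where $\epsilon^2=0$. The class $o\in\mathrm{Ext}^2(\mathcal F_A,\mathcal F_A)$ of $\xi s$ is the obstruction to extending $\mathcal F_A$ to the resulting family over $A[\epsilon]$.

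Since $\mathcal Y\to B$ is locally a product, the sheaf extends locally on $\mathcal Y$. So $o$ maps to zero in $H^0(\mathcal Ext^2)$, and therefore comes from $H^2(\tau_{\le1}R\mathcal Hom(\mathcal F_A,\mathcal F_A))$. Then $o\cup\eta$ comes from
$$H^3\big(\tau_{\le1}R\mathcal Hom(\mathcal F_A,\mathcal F_A)\otimes K\big).$$
This group is zero, because the two cohomology sheaves are supported on a curve. This proves (3).

Up to scale, every nonzero vector $w$ of the normal cone $C_{\mathcal M_k/U}\subset\mathcal M_k\times\mathbb C^a$ arises from an arc $\gamma$ in $U$ with $s(\gamma(t))=t^nw+O(t^{n+1})$ and $n\geq1$. To see this, take an arc through the corresponding point of the blow-up of $U$ along $\mathcal M_k$. By (3), $\tilde\sigma\big(\frac d{dt}s(\gamma(t))\big)=O(t^n)$. The coefficient of $t^{n-1}$ gives $\sigma(w)=0$.

*Step 2: the class.* Let $\mathfrak E_+=\{\mathrm{Re}\,\sigma>0\}$, an open substack of $\mathfrak E$. It lies over $\mathcal M_k\setminus\mathcal M_k^\eta$, and there it is locally the product of a vector bundle stack and a half-plane. So pullback gives isomorphisms, with the same degree shift,
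$$H_*(\mathcal M_k)\cong H_*(\mathfrak E),\qquad H_*(\mathcal M_k\setminus\mathcal M_k^\eta)\cong H_*(\mathfrak E_+).$$
By the five lemma, $H_*(\mathcal M_k^\eta)$ is isomorphic to the homology of $\mathfrak E$ with supports in $\mathfrak E\setminus\mathfrak E_+$. By Step 1, $[\mathfrak C]$ defines an element of the latter group. Let $[\mathcal M_k]^{\rm loc}$ be the corresponding class. The construction commutes with open restriction.

*Step 3: the sign.* In the smooth case, $[\mathfrak C]$ is Poincaré dual to the Thom class of $\mathrm{Ob}$. In a local frame, the conjugate $\bar\sigma$ is a continuous section of $\mathrm{Ob}$ with $\sigma(\bar\sigma)>0$ off $\mathcal M_k^\eta$. So pullback along $\bar\sigma$ inverts the isomorphism of Step 2. Conjugation on $\mathbb C^r$ has degree $(-1)^r$, which gives the formula. ∎

## 4. The identity for regular families

Let $\mathcal Y\to T$ be a family, $\Lambda\subset H^1(\mathcal Y,K)$ a finite-dimensional subspace, and $\mathcal U\subset\mathcal Z_k$ an open set. Call these data *regular* if, for every $z\in\mathcal U$ over $t\in T$, the Kodaira–Spencer and restriction maps

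$$T_tT\to H^1(z^{(2)},\Theta),\qquad \Lambda\to H^1(z^{(2)},K)\tag{4}$$

are surjective. Assume this throughout the section.

Put $B=T\times\Lambda$ and $d=\dim B$. Apply Section 3 to $\mathcal Y\times\Lambda\to B$ with the tautological class $\eta$. Restrict all moduli spaces to the part lying over $\mathcal U\times\Lambda$, using the map $[m]\circ\rho$ for $\mathcal M_{k/m}$.

Let $\mathcal L\subset\mathcal U\times\Lambda$ be the union of the images of $\mathcal R_k^\eta$ and of the $\mathcal M_{k/m}^\eta$ for $m\mid k$. It is closed and analytic, by Remmert's proper mapping theorem. For every $(z,\eta)\in\mathcal L$, the support $|z|$ is the image of a *connected* compact curve in $X_{t,\eta}$. For sheaves this is Lemma 3.2.

Call $(z,\eta)$ *good* if $z=mC$, where $C$ is a smooth rational curve that lifts to a curve $\tilde C\subset X_{t,\eta}$ with normal bundle $\mathcal O\oplus\mathcal O(-1)^2$.

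**Proposition 4.1.** *We have $\dim\mathcal L\le d+1$. Every component of dimension $d+1$ contains a good point that is a smooth point of $\mathcal L$.*

*Proof.* Say that a set has dimension at most $n$ if it is covered by countably many holomorphic images of balls of dimension at most $n$. For analytic sets this agrees with the usual notion. It suffices to show that the good points have dimension at most $d+1$, and the other points of $\mathcal L$ at most $d$.

Let $\Sigma$ be a reduced projective curve, or $\mathbb P^1\times\mathrm{Spec}\,\mathbb C[\epsilon]$. Call $f:\Sigma\to Y_t$ *admissible* if it is finite, factors through $z^{(2)}$ for some $z\in\mathcal U$, and $\mathcal O_{z^{(2)}}\to f_*\mathcal O_\Sigma$ has cokernel of finite length. Then $H^1(z^{(2)},E)\to H^1(\Sigma,f^*E)$ is surjective for every vector bundle $E$.

By (4), the tangent space at an admissible point of the Douady space of pairs $(t,f)$ fits into an exact sequence
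$$0\to H^0(f^*\Theta)\to \mathrm{Tan}\to T_tT\to H^1(f^*\Theta)\to0 .$$
So at admissible points

$$\dim\{(t,f)\}\le\dim T+\chi(f^*\Theta).\tag{5}$$

Also $H^0(f^*K)=0$, so by (4) the condition $f^*\eta=0$ has codimension $-\chi(f^*K)$ in $\Lambda$. The degrees of $f^*\Theta$ and $f^*K$ cancel. Hence at admissible points

$$\dim\{(t,\eta,f):f^*\eta=0\}\le d+4\chi(\mathcal O_\Sigma).\tag{6}$$

Given $(z,\eta)\in\mathcal L$, let $\Sigma$ be the seminormalization of the connected curve over $|z|$. By Lemma 3.1, $f:\Sigma\to Y_t$ is admissible. There are countably many choices of the topological type of $\Sigma$ and the multiplicities of $z$, so we may fix them. If $\Sigma\cong\mathbb P^1$, dividing (6) by $\mathrm{PGL}_2$ gives dimension at most $d+1$. It remains to bound three loci by $d$.

*(i) $\Sigma\not\cong\mathbb P^1$.* Let the normalized components have genera $g_i$, and let the singular points have $r_j\ge2$ branches. Then
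$$\chi(\mathcal O_\Sigma)=\sum_i(1-g_i)-\sum_j(r_j-1).$$
The number of moduli of $\Sigma$, minus $\dim\mathrm{Aut}\,\Sigma$, is $\sum_i(3g_i-3)+\sum_jr_j$. The group $\mathrm{Aut}^0\Sigma$ acts freely on admissible maps and preserves $z$. So by (6) this locus has dimension at most
$$d+4\chi(\mathcal O_\Sigma)+\sum_i(3g_i-3)+\sum_jr_j=d+\chi(\mathcal O_\Sigma)-\sum_j(2r_j-3).$$
Connectedness gives $\chi(\mathcal O_\Sigma)\le1$. Since $\Sigma$ is singular or has positive genus, the bound is at most $d$.

*(ii) $\Sigma\cong\mathbb P^1$, but $f$ is not an embedding.* Let $k'=\deg f^*L$. After reparametrization, $f$ factors through an admissible map from a fixed nodal or cuspidal cubic. By (5), such maps have dimension at most $\dim T+k'$. The vanishing of $\eta$ on $\mathbb P^1$ imposes $k'-1$ conditions, which leaves dimension at most $d+1$. Both cubics have automorphism groups of positive dimension, so this locus has dimension at most $d$.

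*(iii) $f$ embeds $\mathbb P^1$ as $C$, but the point is not good.* The normal bundles of $\tilde C$ and $C$ fit into

$$0\to K|_C\to\tilde N\to N\to0,\tag{7}$$

and $\deg\tilde N=-2$. As $\tilde N\not\cong\mathcal O\oplus\mathcal O(-1)^2$, we have $H^1(\tilde N)\ne0$. So the lift $\tilde f$ satisfies $h^0(\tilde f^*T_X)\ge5$, where $X=X_{t,\eta}$.

A section of $\tilde f^*T_X$ is a map $\mathbb P^1\times\mathrm{Spec}\,\mathbb C[\epsilon]\to X$. If the section is not tangent to $\tilde C$, its image in $H^0(N)$ is nonzero, because $H^0(K|_C)=0$. The projected map is then admissible. By (6), these maps have dimension at most $d+8$. The fibre over $(z,\eta)$ has dimension at least $3+5$, from the choices of parametrization and section. So this locus also has dimension at most $d$. ∎

**Proposition 4.2.** *In $H_{2d+2}(\mathcal U\times\Lambda)$,*
$$\rho_*[\mathcal R_k^\eta]^{\rm vir}=\sum_{m\mid k}m^{-3}(-1)^{k/m-1}[m]_*\rho_*[\mathcal M_{k/m}]^{\rm vir}.$$

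*Proof.* Using $[\mathcal M_{k/m}]^{\rm loc}$, lift both sides to $H_{2d+2}(\mathcal L)$. By Proposition 4.1, it suffices to compare their multiplicities at a good point $(mC,\eta)$ near which $\mathcal L$ is a manifold of dimension $d+1$.

Since $H^1(\tilde N)=0$, a small neighbourhood $S$ of $\tilde C$ in the relative Douady space of $\mathcal X/B$ is smooth over $B$ of relative dimension one. Sending $\tilde C'$ to $m\,q(\tilde C')$, together with its parameter in $\Lambda$, gives a holomorphic map $S\to\mathcal L$. It is injective by Lemma 3.1. It therefore identifies $S$ with an open subset of $\mathcal L$. After shrinking, $S$ consists of good points and its universal curve is $S\times\mathbb P^1$.

*Maps.* By Lemma 3.1, the stable maps over $S$ are exactly the degree $m$ covers $h$ of the curves $\tilde C'$. So
$$S\times\overline M_{0,0}(\mathbb P^1,m)\to\mathcal R_k^\eta|_S$$
is bijective on points and automorphism groups. It is also bijective on tangent spaces, because $H^0(h^*\tilde N)=H^0(\tilde N)$. Its source is smooth, so it is an isomorphism. The obstruction bundle is $R^1\pi_*h^*\tilde N$. By the Aspinwall–Morrison formula [Ma], the left side has multiplicity
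$$\int_{\overline M_{0,0}(\mathbb P^1,m)}e\big(R^1\pi_*h^*\mathcal O(-1)^{2}\big)=m^{-3}.$$

*Sheaves.* By Lemmas 3.1 and 3.2, a sheaf in $\mathcal M^\eta_{k/m'}$ over a point $(mC',\eta')\in S$ is a line bundle on $C'$. So only $m'=m$ contributes. Put $k'=k/m$. There is at most one sheaf over each point of $S$, namely $F=\mathcal O_{C'}(\chi-1)$.

By (7), $H^1(N)=0$. So the Douady space of curves in the threefolds is smooth over $B$ at $C'$, with relative tangent space $H^0(N)=\mathrm{Ext}^1(F,F)$ of dimension $k'$. It is therefore locally isomorphic to $\mathcal M_{k'}$, and $\mathrm{Ob}$ is a bundle of rank $k'-1$ there. The inclusion
$$H^1(C',K)\subset\mathrm{Ext}^1(F,F\otimes K)=\mathrm{Ob}^\vee|_F$$
is an equality, since both sides have dimension $k'-1$.

Thus $\sigma$ is the section $\eta\mapsto\eta|_{C'}$. By (4) it is transverse, already in the $\Lambda$-directions. Its zero locus over $S$ maps biholomorphically onto $S$. By Proposition 3.3, the right side has multiplicity $m^{-3}(-1)^{k'-1}(-1)^{k'-1}=m^{-3}$. ∎

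## 5. Proof of Theorem 3

Let $c\in H_*(Z_k)$ be the difference of the two sides. Rational Borel–Moore homology is dual to compactly supported cohomology. So it suffices to show that $c|_{Z'}=0$ for every relatively compact open set $Z'\subset Z_k$.

Embed $Y$ in $\mathbb P^N$ by a power of $L$ twisted by a line bundle from $T_0$. All cycles in $Z_k$ then have the same degree $e$ in $\mathbb P^N$. In particular they have multiplicity at most $e$ at every point.

**Step 1: the graph trick.** The variety $Z_k$ is quasi-projective. By Jouanolou [Jo], there is a torsor $\tilde Z\to Z_k$ under a vector bundle with $\tilde Z$ affine. Embed $\tilde Z$ as a closed subvariety of $P=\mathbb C^n$. The torsor has a continuous section $\varphi:Z_k\to\tilde Z\subset P$.

The family $Y\times P\to T_0\times P$ has cycle space $Z_k\times P$. Define compact sets
$$\Gamma=\{(z,\varphi(z)):z\in\overline{Z'}\},\qquad Q=\{(y,\varphi(z)):z\in\overline{Z'},\ y\in|z|\}\subset Y\times P .$$

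**Step 2: two Stein open sets cover $Q$.** Let $\tilde{\mathcal C}\subset Y\times\tilde Z$ be the pullback of the universal support. It contains $Q$ and is closed in $\mathbb P^N\times\tilde Z$.

Vanishing on an irreducible curve imposes at least $j+1$ conditions on forms of degree $j$. So for $j>\dim Z_k$, a general hypersurface $D$ of degree $j$ contains no component of any cycle in $Z_k$.

The variety $\tilde{\mathcal C}\cap D$ is then finite over $\tilde Z$, so it is affine. The variety $\tilde{\mathcal C}\setminus D$ is closed in $(\mathbb P^N\setminus D)\times\tilde Z$, so it is also affine. Siu's theorem [Si] says that a Stein subvariety of a complex space has a Stein neighbourhood. It gives Stein open sets $V_1,V_2\subset Y\times P$ containing these two varieties.

**Step 3: enough cocycles.** Let $W\subset V_1\cup V_2$ be a compact analytic subspace and $E$ a vector bundle on $V_1\cup V_2$. By Mayer–Vietoris and Cartan's Theorem B, the map $H^0(V_1\cap V_2,E)\to H^1(W,E)$ is surjective.

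Apply this to the fibres of $\mathcal C^{(2e)}$ for the family $V_1\cup V_2\to T_0\times P$. By Lemma 2.1(b) and the compactness of $\Gamma$, there are finitely many sections
$$v_1,\dots,v_s\in H^0(V_1\cap V_2,\Theta),\qquad \eta_1,\dots,\eta_s\in H^0(V_1\cap V_2,K)$$
whose Čech classes span $H^1$ on these fibres at all points of $\Gamma$. On curves, restriction to a closed subspace is surjective on $H^1$. So by Lemma 2.1(a),

$$\text{the }v_j\text{ span }H^1(z^{(2e)},\Theta)\text{ and the }\eta_j\text{ span }H^1(z^{(2e)},K),\quad\text{for all }z\in\Gamma.\tag{8}$$

**Step 4: regluing.** Choose open sets $V_i'\Subset V_i$ covering $Q$, and an open neighbourhood $\Omega\Subset V_1\cap V_2$ of $\overline{V_1'}\cap\overline{V_2'}$. For $u$ in a small ball $\mathbb B\subset\mathbb C^s$, the time-one flow $\Phi_u$ of $\sum u_jv_j$ is defined near $\overline\Omega$. Glue $V_1'\times\mathbb B$ to $V_2'\times\mathbb B$ by
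$$(x,u)\sim(\Phi_u(x),u)\qquad\text{for }x\in V_1'\cap\Omega\text{ with }\Phi_u(x)\in V_2'.$$
For small $\mathbb B$, the set $\Phi_u(\overline{V_1'}\cap\partial\Omega)$ misses $\overline{V_2'}$. So the graph of the gluing is closed, and the result is Hausdorff.

We obtain a family $\mathcal Y\to T=T_0\times P\times\mathbb B$, whose restriction to $u=0$ is $V_1'\cup V_2'$. The Kodaira–Spencer class of $\partial/\partial u_j$ restricts there to $\pm[v_j]$. Read in the first chart, the $\eta_j$ define classes in $H^1(\mathcal Y,K)$. Let $\Lambda$ be their span.

View $\Gamma$ inside the cycle space of $\mathcal Y$, at $u=0$. Lemma 2.1(a), applied to this *new* family, gives $\mathcal C_z^{(2)}\subset z^{(2e)}$ for $z\in\Gamma$. So by (8), our classes span $H^1(\mathcal C_z^{(2)},\Theta)$ and $H^1(\mathcal C_z^{(2)},K)$ for $z\in\Gamma$. By Lemma 2.1(b) they do so on an open neighbourhood $\mathcal U$ of $\Gamma$. Since $z^{(2)}\subset\mathcal C_z^{(2)}$, the data $(\mathcal Y,\Lambda,\mathcal U)$ are regular.

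**Step 5: specialization.** Pull back the identity of Proposition 4.2 to the submanifold $\{u=0,\ \eta=0\}=T_0\times P$ of $B$. Gysin pullback commutes with proper pushforward and, by (V), with virtual classes.

The set $\mathcal U\times\Lambda$ restricts to an open neighbourhood $O\subset Z_k\times P$ of $\Gamma$. The moduli spaces restrict to the parts of $R_k\times P$ and $M_{k/m,\chi}\times P$ lying over $O$. Using (2), we get
$$(c\times[P])|_O=0 .$$

By compactness, $O$ contains $\{(z,p):z\in Z',\ |p-\varphi(z)|<\delta\}$ for some $\delta>0$. The homeomorphism $(z,p)\mapsto(z,p-\varphi(z))$ of $Z_k\times P$ is properly isotopic to the identity, so it preserves $c\times[P]$. It carries this set to the product of $Z'$ with a ball. The Künneth isomorphism now gives $c|_{Z'}=0$. ∎

## 6. Proofs of Theorems 1 and 2

Take $\chi=1$. Stability then means that every nonzero proper subsheaf has Euler characteristic at most zero, so it does not depend on the polarization.

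**Proof of Theorem 1.** Take $T_0$ to be a point. The variety $Z_k$ is compact. For $Y=\mathrm{Tot}_S(L_1)$ this holds because every compact curve lies in the zero section. In that case $-K_Y$ is ample, being the pullback of an ample line bundle under an affine morphism.

As in [Pa], primary insertions come from $Z_k$. Let $p:\mathcal C\to Z_k$ be the universal support. Since $R^ip_*\mathbb Q=0$ for $i>2$, a morphism $Rp_*\mathbb Q\to\mathbb Q[-2]$ is the same as a map of sheaves $R^2p_*\mathbb Q\to\mathbb Q$. It is therefore determined by its stalks. Integration over the cycle defines such a map, and hence classes $\tau_Z(\gamma)\in H^{*-2}(Z_k)$.

The same uniqueness holds after base change. It shows that $\tau_Z(\gamma)$ pulls back to $\tau(\gamma)$ on $M_\beta$ and to $\pi_*f^*\gamma$ on $R_k$. It also shows that $[m]^*\tau_Z(\gamma)=m\,\tau_Z(\gamma)$.

Pair Theorem 3 with $1_\beta\prod_{i=1}^n\tau_Z(\gamma_i)$, where $1_\beta$ is the characteristic function of the cycles of class $\beta$. By the usual compatibility of virtual classes with forgetting marked points, the left side gives $\mathrm{GW}_\beta(\gamma_1,\dots,\gamma_n)$. The $m$-th term on the right gives $m^{n-3}\sum_{m\beta'=\beta}\mathrm{DT}_{\beta'}(\gamma_1,\dots,\gamma_n)$. This is (1). ∎

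**Proof of Theorem 2.** The bundle $K_Y^{-1}$ is the pullback of $\mathcal O(l_1+l_2+2)$ under an affine morphism, so it is ample. Put $k=d(l_1+l_2+2)$. Then $(-1)^{k-1}=(-1)^{d(l_1+l_2)-1}$, which is the sign used in [C1].

Let $G=(\mathbb C^*)^2$. Apply Theorem 3 to the approximate Borel constructions
$$Y\times_G(\mathbb C^{N+1}\setminus0)^2\to(\mathbb P^N)^2,\qquad N\gg0 .$$
This gives the identity of Theorem 3 in the $G$-equivariant Borel–Moore homology of $Z_k$, with the natural linearization of $K_Y$.

The only $G$-invariant irreducible compact curve in $Y$ is the zero section, so $Z_k^G$ is one point. By the localization theorem, the equivariant homology of $Z_k$ becomes $\mathbb Q(\lambda_1,\lambda_2)$ after extending scalars, generated by the class of that point. The maps $[m]_*$ preserve these generators. By virtual localization [GP], the coefficients of $\mathsf G_k$ and $\mathsf D_{k,1}$ are $\mathrm{GW}_d$ and $\mathrm{DT}_d$. Finally, $Z_{k/m}$ is empty unless $m\mid d$. The formula follows. ∎
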